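# Lower bounds for Hilbert's thirteenth problem with radicals and in bounded depth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the general polynomial of degree $n\ge 8$ has essential dimension greater than $n/8$ over every solvable extension of its field of coefficients. This answers a question of Chernousov, Gille and Reichstein in the negative.

More generally, suppose a root is expressed using arithmetic, radicals, and algebraic functions of $d$ variables, the last nested at most $s$ deep. We show that $n<4(2d)^s$. We also give an explicit algebraic function of $N$ variables for which every such formula has $sd\ge N$, and we show that 23 of the 26 sporadic groups have no solvably versal curve. The obstruction is wild inertia, twisted by a perfect group, which appears after reduction modulo $p$.

## 1. Introduction

In this introduction $k$ is algebraically closed of characteristic $0$, for instance $k=\mathbb C$. Let
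$$f_n(x)=x^n+a_1x^{n-1}+\dots+a_n,\qquad K=k(a_1,\dots,a_n)$$
be the general polynomial and its field of coefficients.

The *essential dimension of $f_n$ over* an extension $L/K$ is the least number of independent parameters to which a Tschirnhaus transformation defined over $L$ can reduce $f_n$. Klein's resolvent problem asks how small this number becomes when $L$ is generated by "accessory irrationalities", such as radicals.

The algebraic form of Hilbert's thirteenth problem asks for the *resolvent degree* $\mathrm{RD}(n)$. This is the least $d$ such that a root of $f_n$ is a superposition of arithmetic operations and algebraic functions of $d$ variables [AS, Br, FW1].

### 1.1. What was known

The best general upper bound is $\mathrm{RD}(n)\le n-2-\lfloor\sqrt{n-2}\rfloor$ for $n\geq5$, due to Reichstein and Scavia [RS]. Gómez-Gonzáles, Sutherland and Wolfson [GSW] gave upper bounds for the sporadic groups. It is not known whether $\mathrm{RD}(n)>1$ for any $n$.

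The known lower bounds restrict the allowed operations severely.

* Without accessory irrationalities, $f_n$ needs at least $\lfloor n/2\rfloor$ parameters (Buhler–Reichstein [BR]). Essential dimension at a prime $p$ gives bounds over extensions of degree prime to $p$. These arguments give nothing once arbitrary radicals are allowed.
* There are recent results for accessory extensions of bounded degree. Farb and Wolfson [FW2] showed, for example, that an extension of degree at most $6$ cannot reduce the generic $A_7$-extension to one parameter. Shukla [Sh] showed that an extension reducing $f_n$, $n\ge6$, to one parameter has degree divisible by $6$.
* The topological bounds of Arnold [Ar] and Khovanskii [Kh] concern entire algebraic functions and do not allow division.

Chernousov, Gille and Reichstein [CGR, Problem 9.3] asked whether *every* torsor under a finite group acquires essential dimension at most $1$ over an abelian, or at least a solvable, extension. To my knowledge no counterexample was known to either version. The authors of [GSW] recast the question in terms of solvable points on twisted curves. They observe that the usual cohomological obstructions vanish over solvably closed fields, and they ask for new ones.

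### 1.2. Results

**Theorem A.** *Let $n\ge8$. Over every solvable extension $L/K$, the essential dimension of $f_n$ is at least $\lfloor n/8\rfloor+1$.*

*The same bound holds if $L$ is obtained by any tower of radicals and equations of degree at most $6$. If radicals and equations of degree at most $r$ are allowed, where $r\ge4$ and $n\ge 2r+2$, the essential dimension is at least $\lfloor n/(2r+2)\rfloor+1$.*

So the number of parameters in Klein's problem with radicals grows linearly in $n$.

We next allow arbitrary algebraic functions as accessory irrationalities. For a field $E\supseteq k$, let $E\langle d\rangle$ be the field generated over $E$ by all elements that are algebraic over some $k(u_1,\dots,u_d)$ with $u_i\in E$. Let $E^{\rm sol}$ be the solvable closure. For positive integers $d_j$, put
$$K[\emptyset]=K^{\rm sol},\qquad K[d_1,\dots,d_s]=\big(K[d_1,\dots,d_{s-1}]\langle d_s\rangle\big)^{\rm sol}.$$
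An element *has a formula of type $(d_1,\dots,d_s)$* if it lies in $K[d_1,\dots,d_s]$.

Such a formula may use any number of algebraic functions, of any degrees. They are arranged in $s$ layers, and those in layer $j$ have at most $d_j$ arguments. Arithmetic, including division, and arbitrarily nested radicals may be used anywhere at no cost.

Let $\mathrm{RD}_s(n)$ be the least $d$ such that a root of $f_n$ has a formula of type $(d,\dots,d)$ with $s$ layers. Then $\mathrm{RD}(n)=\min_s\mathrm{RD}_s(n)$ for $n\ge2$.

**Theorem B.** *If a root of $f_n$ has a formula of type $(d_1,\dots,d_s)$ with $s\ge1$, then*
$$n<2^{s+2}\,d_1\cdots d_s .$$
*In particular $\mathrm{RD}_s(n)>\frac12(n/4)^{1/s}$, which tends to infinity with $n$ for every $s$. If equations of degree at most $r$ (where $r\ge4$) may also be solved at no cost, then $n<(r+1)2^s d_1\cdots d_s$.*

For example, a solution of $f_n$ by algebraic functions of one variable must nest non-solvable functions more than $\log_2n-2$ deep.

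For other equations we get a sharp bound.

**Theorem C.** *Let $N\ge1$ and $m_i=(4^i-1)/3$. Define an algebraic function $y$ of $a_1,\dots,a_N$ by*
$$y^{m_{N+1}}+a_Ny^{m_N}+\dots+a_2y^{5}+a_1y+1=0.$$
*Every formula for $y$ of type $(d_1,\dots,d_s)$ satisfies $d_1+\dots+d_s\ge N$.*

Equality holds for the tautological formula of type $(N)$. Thus, for all $d$ and $s$, there is an algebraic function of $sd+1$ variables that is not a depth-$s$ superposition of algebraic functions of $d$ variables.

We also obtain lower bounds in the setting of [GSW].

**Theorem D.** *Let $V$ be a faithful representation of a finite group $G$ over $k$. In each case below, $k(V)/k(V)^G$ has essential dimension at least $\ell$ over every solvable extension of $k(V)^G$. Hence every solvably versal $G$-variety has dimension at least $\ell$.*

| $\ell$ | $G$ |
|---|---|
| $N$ | any group containing $\mathrm{SL}_{N+1}(\mathbb F_q)$, $q\ge4$ |
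| 2 | $W(E_6),\ W(E_7),\ W(E_8),\ \mathrm{M}_{22},\ \mathrm M_{23},\ \mathrm J_2,\ \mathrm J_3,\ \mathrm{HS},\ \mathrm{McL},\ \mathrm{He},\ \mathrm{Ru},\ \mathrm{O'N}$ |
| 3 | $\mathrm M_{24},\ \mathrm{Co}_3,\ \mathrm{Co}_2,\ \mathrm{Suz},\ \mathrm{Fi}_{22},\ \mathrm{Fi}_{23},\ \mathrm{HN},\ \mathrm{Ly}$ |
| 4 | $\mathrm{Co}_1,\ \mathrm J_4,\ \mathrm{Fi}_{24}',\ \mathrm{Th},\ \mathrm B$ |
| 5 | the Monster $\mathrm M$ |

Klein reduced the quintic to one parameter over a quadratic extension of $K(\sqrt\Delta)$, where $\Delta$ is the discriminant. No abelian extension does this in any higher degree.

**Theorem E.** *For $n\ge6$, the polynomial $f_n$ has essential dimension at least $2$ over every abelian extension of $K(\sqrt\Delta)$.*

**What is not proved.** We do not show that $\mathrm{RD}(n)>1$: for fixed $n$, Theorem B says nothing once $s$ is large. The solvable version of [CGR, Problem 9.3] also remains open for some individual groups, including $A_6$ and $A_7$.

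### 1.3. The idea

Let $A_8$ act linearly in characteristic $2$. On a suitable model there is a divisor whose stabilizer contains $\mathbb F_2^3\rtimes \mathrm{GL}_3(\mathbb F_2)$ and which is fixed pointwise by $\mathbb F_2^3$.

Radicals destroy tame inertia. But this wild inertia group is generated by its commutators with a perfect group, so it survives every solvable base change. An equivariant map to a faithful $A_8$-curve must then contract the divisor to a point with non-solvable stabilizer, which is impossible.

In general, a compression loses a dimension along such a divisor, and we iterate on the residue field. Reduction modulo $2$ carries the bounds to characteristic $0$.

Several ingredients have precedents. Induction through residue fields appears in [BR], with central tame inertia. Comparison of characteristics $0$ and $p$ appears in [BRV] for essential dimension and in [Re] for resolvent degree. Pál [Pa] used non-solvable residue extensions to construct curves without solvable points. The equation of Theorem C lifts one of Abhyankar's projective polynomials [Ab].

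## 2. Layered closures

From now on $k$ is algebraically closed of any characteristic, and fields contain $k$. We write $\Gamma_K=\operatorname{Aut}(\overline K/K)$. Its closed subgroups correspond to the perfect fields between $K$ and $\overline K$. For a finite group $G$, let $R(G)$ be its largest solvable normal subgroup and $O_p(G)$ its largest normal $p$-subgroup.

Fix a class $\mathcal C$ of finite groups that contains the solvable groups and is closed under subgroups, quotients and extensions. The examples we need are the classes $\mathcal C_r$ of groups whose non-abelian composition factors are subquotients of $S_r$. In particular, $\mathcal C_4$ is the class of solvable groups.

For a profinite group $\Gamma$, let $\Gamma^\infty$ be the smallest closed normal subgroup with pro-$\mathcal C$ quotient. For a continuous homomorphism $\varphi$ and a closed subgroup $\Gamma'\subseteq\Gamma$, we have
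$$\varphi(\Gamma^\infty)=\varphi(\Gamma)^\infty,\qquad (\Gamma')^\infty\subseteq\Gamma^\infty,\qquad(\Gamma^\infty)^\infty=\Gamma^\infty.\tag{1}$$
The first two statements follow from closure under quotients and subgroups. By the first, the third reduces to finite groups, where it follows from closure under extensions.

Let $K^{\mathcal C}\subseteq\overline K$ be the fixed field of $\Gamma_K^\infty$. For a possibly empty sequence $\mathbf d=(d_1,\dots,d_s)$, define $K[\mathbf d]$ as in §1.2, with $(\cdot)^{\mathcal C}$ in place of $(\cdot)^{\rm sol}$. Put $|\mathbf d|=\sum d_j$. The construction and (1) give the following two properties.

* **(F1)** The field $K[\mathbf d]$ is perfect and normal over $K$, and $\Gamma_{K[\mathbf d]}^\infty=\Gamma_{K[\mathbf d]}$. So $K[\mathbf d]$ is closed under radicals. If $\mathcal C=\mathcal C_r$, it is also closed under solving equations of degree at most $r$.
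* **(F2)** If $K\subseteq K'$, then $K[\mathbf d]\subseteq K'[\mathbf d]$. Equality holds if $K'\subseteq K^{\mathcal C}$, for example if $K'/K$ is purely inseparable.

For subfields $M,E$ of an algebraically closed field with $ME/E$ finite, put
$$\operatorname{ed}(M\mid E)=\min\{\operatorname{trdeg}_kF:\ k\subseteq F\subseteq E,\ \ M\subseteq E\overline F\}.$$
If a polynomial or torsor with splitting field $M$ descends, over $E$, to a subfield $F$, then $M\subseteq E\overline F$. So lower bounds for $\operatorname{ed}(M\mid E)$ are lower bounds for the usual essential dimension.

The number $\operatorname{ed}(M\mid E)$ vanishes exactly when $M\subseteq E$, and it does not increase when $E$ grows. By (F2), for $M/K$ finite,
$$K\subseteq K',\quad M'\subseteq MK'\quad\Longrightarrow\quad\operatorname{ed}(M'\mid K'[\mathbf d])\le\operatorname{ed}(M\mid K[\mathbf d]).\tag{2}$$

## 3. Inertia that survives

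Let $v$ be a real-valued valuation on $\overline K$, not necessarily trivial on $k$. Write $Fv$ for the residue field of a subfield $F$. The field $kv$ is algebraically closed, and it serves as the base field for all constructions on residue fields.

We use the following standard facts, for $k\subseteq F\subseteq\overline K$. See [EP, Chapters 3 and 5] or [Ne, Chapter II, §9].

* **(V1)** The field $\overline Fv$ is an algebraic closure of $Fv$. The decomposition group $Z_F\subseteq\Gamma_F$, the stabilizer of $v|_{\overline F}$, surjects onto $\Gamma_{Fv}$. The kernel $I_F$, the inertia group, is prosolvable. It is trivial if $v$ is trivial on $F$.
* **(V2)** If $M/F$ is finite Galois, then $Z_F$ and $I_F$ map onto the decomposition group $D$ and the inertia group $P$ of $v|_M$. The extension $Mv/Fv$ is finite and normal, with automorphism group $D/P$.
* **(V3)** If $\operatorname{trdeg}_kF$ is finite, then $\operatorname{trdeg}_{kv}Fv\le\operatorname{trdeg}_kF$. The inequality is strict if $v$ is trivial on $k$ and nontrivial on $F$.

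Put $\kappa=Kv$, and let $\pi:Z_K\to\Gamma_\kappa$ be the natural surjection. Define
$$Z_{\mathbf d}=\pi^{-1}(\Gamma_{\kappa[\mathbf d]}),\qquad U_{\mathbf d}=Z_{\mathbf d}^\infty .$$
By (1) and (F1),
$$U_{\mathbf d}^\infty=U_{\mathbf d},\qquad\pi(U_{\mathbf d})=\Gamma_{\kappa[\mathbf d]}.\tag{3}$$

**Lemma 3.1.** *The group $U_{\mathbf d}$ fixes $K[\mathbf d]$ pointwise, and $K[\mathbf d]v\subseteq\kappa[\mathbf d]$.*

*Proof.* The second assertion follows from the first by (3). We prove the first by induction on the length of $\mathbf d$. For the empty sequence, $U_\emptyset\subseteq\Gamma_K^\infty$ by (1).

Assume the lemma for $\mathbf d$. Let $\mathbf d'=(\mathbf d,d)$ and $U=U_{\mathbf d'}$. Since $U\subseteq U_{\mathbf d}$, the group $U$ fixes $K[\mathbf d]$.

Let $F\subseteq K[\mathbf d]$ have transcendence degree at most $d$. Then $Fv\subseteq\kappa[\mathbf d]$ by induction, and $Fv$ has transcendence degree at most $d$ by (V3). Hence $\overline Fv\subseteq\kappa[\mathbf d']$. It follows that restriction to $\overline F$ maps $U$ into $I_F$. As $I_F$ is prosolvable and $U=U^\infty$, the image is trivial.

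So $U$ fixes every such $\overline F$, and therefore fixes $K[\mathbf d]\langle d\rangle$. Finally,
$$U=U^\infty\subseteq\Gamma_{K[\mathbf d]\langle d\rangle}^\infty=\Gamma_{K[\mathbf d']}.\qquad\square$$

**Proposition 3.2.** *Let $M/K$ be finite Galois with group $D$, and suppose that $v|_M$ is $D$-invariant. Let $P$ be the kernel of the action of $D$ on $\mu=Mv$, and let $H=D/P$. Let $R$ be a solvable normal subgroup of $D$.*

*(a) We have*
$$\operatorname{ed}(M^R\mid K[\mathbf d])\ \ge\ \operatorname{ed}\big(\mu^{R(H)}\mid \mu^H[\mathbf d]\big).$$

*(b) Let $H_{\mathbf d}$ be the image of $\Gamma_{\mu^H[\mathbf d]}$ in $H$, and let $S$ be its preimage in $D$. If $v$ is trivial on $k$ and $[P,S^\infty]\not\subseteq R$, then the inequality in (a) is strict.*

*Proof.* By (V2), $\mu^H/\kappa$ is purely inseparable, so $\mu^H[\mathbf d]=\kappa[\mathbf d]$. Let $\rho:\Gamma_K\to D$ and $\bar\rho:\Gamma_\kappa\to H$ be the natural surjections. On $Z_K$, the map $\bar\rho\pi$ is $\rho$ modulo $P$.

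Choose $F\subseteq K[\mathbf d]$ of minimal transcendence degree with $M^R\subseteq K[\mathbf d]\overline F$. By Lemma 3.1, $Fv\subseteq\kappa[\mathbf d]$, and the group $U=U_{\mathbf d}$ fixes $K[\mathbf d]$. Restriction gives a homomorphism $\theta:U\to Z_F$. Its kernel fixes $K[\mathbf d]\overline F$, so
$$\rho(\ker\theta)\subseteq R.\tag{4}$$

(a) Let $J=\theta^{-1}(I_F)$. This is the group of elements of $U$ that act trivially on $\overline{Fv}$. By (3),
$$\pi(J)=\Gamma_{\kappa[\mathbf d]\overline{Fv}}.$$
The group $\rho(J)$ is solvable, by (4) and (V1). Since $J$ is normal in $U$, the group $\bar\rho\pi(J)$ is a solvable normal subgroup of $\bar\rho\pi(U)=H_{\mathbf d}$.

By (F1), $H_{\mathbf d}$ is normal in $H$, so $R(H_{\mathbf d})\subseteq R(H)$. Thus $\pi(J)$ fixes $\mu^{R(H)}$, which means that $\mu^{R(H)}\subseteq\kappa[\mathbf d]\overline{Fv}$. Therefore
$$\operatorname{ed}(\mu^{R(H)}\mid\kappa[\mathbf d])\le\operatorname{trdeg}_{kv}Fv\le\operatorname{trdeg}_kF.\tag{5}$$

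(b) Both $I_K$ and $U$ are normal in $Z_{\mathbf d}$, so $[I_K,U]\subseteq I_K\cap U$. We have $\rho(I_K)=P$ and $\rho(Z_{\mathbf d})=S$, hence $\rho(U)=S^\infty$. Thus
$$\rho(I_K\cap U)\supseteq[P,S^\infty].$$
By the hypothesis and (4), $\theta(I_K\cap U)$ is nontrivial. This group lies in $I_F$, so $v$ is nontrivial on $F$. By (V3), the second inequality in (5) is strict. $\square$

## 4. Generic extensions

For a finite-dimensional representation $V$, we regard the elements of $V$ as linear forms and write $k(V)=\operatorname{Frac}\operatorname{Sym}V$. For a finite group $G$, define
$$e_k(G;\mathbf d)=\min_V\ \operatorname{ed}\big(k(V)^{R(G)}\ \big|\ k(V)^G[\mathbf d]\big),$$
where $V$ runs over the faithful representations of $G$ over $k$. For every such $V$ and every field $L$ with $k(V)^G\subseteq L\subseteq k(V)^G[\mathbf d]$,
$$\operatorname{ed}(k(V)\mid L)\ge e_k(G;\mathbf d).\tag{6}$$

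**Lemma 4.1.** *If $H\subseteq G$, then $e_k(H;\mathbf d)\le e_k(G;\mathbf d)$.*

*Proof.* Since $R(G)\cap H\subseteq R(H)$, we have $k(V)^{R(H)}\subseteq k(V)^{R(G)}k(V)^H$. Apply (2). $\square$

A finite group $G$ is *quasisimple* if it is perfect and $G/Z(G)$ is non-abelian simple. Then every proper normal subgroup is central, and $R(G)=Z(G)$.

**Lemma 4.2.** *Let $G$ be quasisimple.*

*(a) We have $e_k(G;\mathbf d)\ge1$ if and only if $\Gamma_{k(V)^G[\mathbf d]}\to G$ is onto for every faithful $V$. In that case $G=G^\infty$.*

*(b) If $G\notin\mathcal C$, then $e_k(G;\emptyset)\ge1$.*

*(c) If $e_k(G;\mathbf d)>d$, then $e_k(G;(\mathbf d,d))\ge1$.*

*Proof.* Fix $V$, put $K=k(V)^G$, and let $\rho:\Gamma_K\to G$ be the natural map.

(a) The subgroup $\rho(\Gamma_{K[\mathbf d]})$ is normal, so it is either central or all of $G$. It is central exactly when $k(V)^{R(G)}\subseteq K[\mathbf d]$. The last assertion follows from (1) and (F1).

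(b) We have $\rho(\Gamma_{K[\emptyset]})=G^\infty$. If this group were central, $G$ would lie in $\mathcal C$.

(c) For $F\subseteq K[\mathbf d]$ of transcendence degree at most $d$, put $J_F=\Gamma_{K[\mathbf d]\overline F}$. This is a closed normal subgroup of $\Gamma_{K[\mathbf d]}$. By (a), $\rho(J_F)$ is normal in $G$, and by hypothesis it is not central. So $\rho(J_F)=G$.

If two normal subgroups $J,J'$ map onto $G$, then so does $J\cap J'\supseteq[J,J']$, because $G$ is perfect. Hence all finite intersections of the $J_F$ map onto $G$. By compactness, so does $\bigcap_FJ_F=\Gamma_{K[\mathbf d]\langle d\rangle}$. By (1), the image of $\Gamma_{K[\mathbf d,d]}$ is $G^\infty=G$. $\square$

If $\operatorname{char}k=0$ and $p$ is a prime, fix an extension of the $p$-adic valuation to $k$. Let $\mathcal O$ be its valuation ring and $k_p$ its residue field.

**Proposition 4.3 (reduction modulo $p$).** *If $\operatorname{char}k=0$ and $O_p(G)=1$, then $e_k(G;\mathbf d)\ge e_{k_p}(G;\mathbf d)$.*

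*Proof.* Let $V$ be faithful. Let $\Lambda$ be the $\mathcal O$-span of the $G$-translates of a basis. It is finitely generated and torsion-free, hence free. The Gauss valuation on $k(V)$ attached to a basis of $\Lambda$ is $G$-invariant. Its residue field is $k_p(V_p)$, where $V_p=\Lambda\otimes_{\mathcal O}k_p$.

Roots of unity of order prime to $p$ remain distinct in $k_p$. So the kernel of $G$ on $V_p$ is a normal $p$-subgroup, and is therefore trivial. Extend the valuation to $\overline{k(V)}$ and apply Proposition 3.2(a) with $D=H=G$ and $R=R(G)$. $\square$

Now suppose that $\operatorname{char}k=p$ and that a $p$-group $P$ acts on $V$. The *$P$-filtration* of $V$ is defined by
$$V^0=V,\qquad V^{i+1}=\operatorname{span}\{gx-x:\ g\in P,\ x\in V^i\}.$$
It reaches $0$, because the augmentation ideal of $kP$ is nilpotent. It is preserved by the normalizer of $P$.

**Proposition 4.4 (gaining a dimension).** *Let $\operatorname{char}k=p$. Let $D\subseteq G$, and put $P=O_p(D)$ and $H=D/P$. Let $T\subseteq H$ be a quasisimple subgroup with $e_k(T;\mathbf d)\ge1$, and let $\widetilde T$ be its preimage in $D$. If $[P,\widetilde T^\infty]\not\subseteq R(G)$, then*
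$$e_k(G;\mathbf d)\ge e_k(H;\mathbf d)+1.$$

If $T$ lifts to a subgroup of $D$, that subgroup lies in $\widetilde T^\infty$, since $T=T^\infty$. It then suffices to check that $[P,T]\not\subseteq R(G)$.

*Proof.* Let $V$ be a faithful representation of $G$. Choose a basis $x_1,\dots,x_m$ adapted to the $P$-filtration, with $x_j\in V^{w_j}\setminus V^{w_j+1}$. Let $D$ act on $M=k(V)(t)$, fixing the new variable $t$. Put $y_j=x_j/t^{w_j}$, so that $M=k(y_1,\dots,y_m,t)$. For $g\in D$,
$$gy_j=\sum_{i:\,w_i\ge w_j}g_{ij}\,t^{w_i-w_j}y_i,\qquad g_{ij}\in k.$$
Hence the $t$-adic valuation of $k(y_1,\dots,y_m)(t)$ is $D$-invariant. Its residue field is $D$-equivariantly isomorphic to $\mu=k(\operatorname{gr}V)$, where $\operatorname{gr}V=\bigoplus V^i/V^{i+1}$.

The kernel of $D$ on $\operatorname{gr}V$ contains $P$. It acts unipotently and faithfully on $V$, so it is a normal $p$-subgroup of $D$, and hence equals $P$. Thus $\operatorname{gr}V$ is a faithful representation of $H$.

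Apply Proposition 3.2 to $M/M^D$ with $R=R(G)\cap D$. By Lemma 4.2(a), $\Gamma_{\mu^T[\mathbf d]}$ maps onto $T$. Since $\mu^H[\mathbf d]\subseteq\mu^T[\mathbf d]$, we get $H_{\mathbf d}\supseteq T$. So $S^\infty\supseteq\widetilde T^\infty$, and the hypothesis of part (b) holds. Using (2) and $M^R=k(V)^{R(G)}M^D$, we obtain
$$\operatorname{ed}\big(k(V)^{R(G)}\mid k(V)^G[\mathbf d]\big)\ge\operatorname{ed}(M^R\mid M^D[\mathbf d])>\operatorname{ed}(\mu^{R(H)}\mid\mu^H[\mathbf d])\ge e_k(H;\mathbf d).\qquad\square$$

## 5. The general polynomial: Theorems A and B

Until Theorem 5.2, let $\operatorname{char}k=2$.

Call an integer $b\geq 5$ a *block size for $\mathbf d$* if $A_b$ has a subgroup $P\rtimes T$ such that

* $P$ is a $2$-group;
* $T$ is non-abelian simple and acts nontrivially on $P$;
* $e_k(T;\mathbf d)\ge1$.

We use the subgroups
$$\mathbb F_2^3\rtimes\mathrm{GL}_3(\mathbb F_2)\subseteq A_8,\qquad(\mathbb Z/2)^{m-1}\rtimes A_m\subseteq A_{2m}\quad(m\ge5).\tag{7}$$
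The first is the affine group of $\mathbb F_2^3$. It is perfect, so it consists of even permutations. In the second, $A_m$ permutes $m$ pairs, and $(\mathbb Z/2)^{m-1}$ switches an even number of them.

**Lemma 5.1.** *Let $b$ be a block size for $\mathbf d$.*

*(a) For $n\ge b$, we have $e_k(A_n;\mathbf d)\ge\lfloor n/b\rfloor+1$.*

*(b) For $d\ge1$ and $n\ge db$, we have $e_k(A_n;(\mathbf d,d))\ge1$. Hence $2db$ is a block size for $(\mathbf d,d)$.*

*Proof.* (a) Let $j=\lfloor n/b\rfloor$, and put $G_i=A_b^{\,i}\times T^{j-i}$ for $0\le i\le j$. Then $G_j\subseteq A_n$ and $R(G_i)=1$. By Lemma 4.1, $e_k(G_0;\mathbf d)\ge1$.

For $i\ge1$, consider
$$D=A_b^{\,i-1}\times(P\rtimes T)\times T^{j-i}\subseteq G_i.$$
Here $O_2(D)=P$, $D/P\cong G_{i-1}$, and $[P,T]\ne1$ for the middle factor $T$. Proposition 4.4 gives $e_k(G_i;\mathbf d)\ge e_k(G_{i-1};\mathbf d)+1$. So $e_k(A_n;\mathbf d)\ge e_k(G_j;\mathbf d)\ge j+1$.

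(b) By (a), $e_k(A_n;\mathbf d)>d$, so Lemma 4.2(c) applies. For the last assertion, use the second subgroup in (7) with $m=db$. $\square$

**Theorem 5.2.** *Let $\operatorname{char}k$ be $0$ or $2$. Let $(\mathcal C,b_0)$ be either $(\mathcal C_6,8)$ or $(\mathcal C_r,2r+2)$ with $r\ge4$. For $\mathbf d=(d_1,\dots,d_s)$ with $s\geq 0$, put $b=2^sd_1\cdots d_s\,b_0$. Then:*

*(a) $e_k(S_n;\mathbf d)\ge\lfloor n/b\rfloor+1$ for $n\ge b$;*

*(b) if $s\ge1$, then $e_k(S_n;\mathbf d)\ge1$ for $n\ge b/2$.*

*Proof.* By Lemma 4.1 and Proposition 4.3, it suffices to treat $A_n$ in characteristic $2$.

The simple group $\mathrm{GL}_3(\mathbb F_2)$ is not in $\mathcal C_6$, since $7$ divides its order. The simple group $A_{r+1}$ is not in $\mathcal C_r$, since its order exceeds $r!$. By Lemma 4.2(b) and (7), $b_0$ is a block size for $\emptyset$.

By Lemma 5.1(b) and induction, $2^id_1\cdots d_i\,b_0$ is a block size for $(d_1,\dots,d_i)$. Now (a) follows from Lemma 5.1(a) with $i=s$, and (b) follows from Lemma 5.1(b) with $i=s-1$. $\square$

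*Proof of Theorems A and B.* The splitting field of $f_n$ is $k(V)$, where $V$ is the permutation representation of $S_n$, and $K=k(V)^{S_n}$.

By (F1), each field $L$ in Theorem A lies in $K[\emptyset]$ for the appropriate class $\mathcal C$. So Theorem A follows from (6) and Theorem 5.2(a) with $s=0$.

If one root of $f_n$ lies in $K[\mathbf d]$, then all roots do, since $K[\mathbf d]/K$ is normal. Then $e_k(S_n;\mathbf d)=0$, and Theorem 5.2(b) gives $n<b/2$. This is Theorem B. $\square$

## 6. Linear groups: Theorem C

**Proposition 6.1.** *Let $q\ge4$ be a power of $p$ with $\mathrm{SL}_2(\mathbb F_q)\notin\mathcal C$, and let $\operatorname{char}k$ be $0$ or $p$. For $N>|\mathbf d|$,*
$$e_k(\mathrm{SL}_{N+1}(\mathbb F_q);\mathbf d)\ge N-|\mathbf d|.$$

*Proof.* Put $G_N=\mathrm{SL}_{N+1}(\mathbb F_q)$. For $N\ge1$ this group is quasisimple and $O_p(G_N)=1$. By Proposition 4.3 we may assume $\operatorname{char}k=p$.

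The stabilizer of a nonzero vector in $G_{N+1}$ is $P\rtimes G_N$, with $P\cong\mathbb F_q^{N+1}$. The group $[P,G_N]=P$ is not central in $G_{N+1}$. By Proposition 4.4,
$$e_k(G_N;\mathbf d)\ge1\quad\Longrightarrow\quad e_k(G_{N+1};\mathbf d)\ge e_k(G_N;\mathbf d)+1.$$
For a given $\mathbf d$, it therefore suffices to prove the case $N=|\mathbf d|+1$.

We induct on the length of the sequence. For the empty sequence, apply Lemma 4.2(b). For $(\mathbf d,d)$ and $N=|\mathbf d|+d+1$, the inductive hypothesis gives $e_k(G_N;\mathbf d)\ge d+1$, and Lemma 4.2(c) applies. $\square$

*Proof of Theorem C.* We prove the statement for any $q$ and $\mathcal C$ as in Proposition 6.1, with $m_i=(q^i-1)/(q-1)$. Theorem C is the case $q=4$, $\mathcal C=\mathcal C_4$.

Let $\operatorname{char}k=0$, let $K=k(a_1,\dots,a_N)$, and suppose that
$$h(y)=y^{m_{N+1}}+a_Ny^{m_N}+\dots+a_1y+1$$
has a root in $K[\mathbf d]$. As a polynomial in $a_1$, $h$ is linear with coprime coefficients. By Gauss's lemma it is irreducible over $K$, so it splits over $K[\mathbf d]$.

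Give $K$ the Gauss valuation with residue field $\kappa=k_p(a_1,\dots,a_N)$, and extend it to $\overline K$. The roots of $h$ are integral. By Lemma 3.1, the reduction $\bar h$ splits over $\kappa[\mathbf d]$. This field is closed under radicals, so it also splits
$$Y\bar h(Y^{q-1})=Y^{q^{N+1}}+a_NY^{q^N}+\dots+a_1Y^q+Y.\tag{8}$$

Now let $G=\mathrm{SL}_{N+1}(\mathbb F_q)$ act linearly on $M=k_p(x_0,\dots,x_N)$, and let $W$ be the $\mathbb F_q$-span of the $x_i$. By the classical identity of Moore and Dickson,
$$\prod_{w\in W}(Y-w)=Y^{q^{N+1}}+c_NY^{q^N}+\dots+c_1Y^q+c_0Y,\qquad c_i\in M^G.$$
The $c_i$ are algebraically independent, because $M$ is algebraic over $k_p(c_0,\dots,c_N)$.

Choose $\lambda$ with $\lambda^{q^{N+1}-1}=c_0$, and put $a_i'=c_i\lambda^{q^i-q^{N+1}}$ for $1\le i\le N$. The $a_i'$ are algebraically independent, so $a_i\mapsto a_i'$ embeds $\kappa$ in $M^G(\lambda)$. Under this embedding, the roots of (8) are the elements $w/\lambda$. By (F2), they lie in $M^G(\lambda)[\mathbf d]=M^G[\mathbf d]$.

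Hence $M\subseteq M^G[\mathbf d]$ and $e_{k_p}(G;\mathbf d)=0$. Proposition 6.1 forces $|\mathbf d|\ge N$. $\square$

## 7. Solvable versality: Theorem D

In this section $\mathcal C$ is the class of solvable groups and $\mathbf d=\emptyset$.

Let $G$ be non-abelian simple. Suppose $G$ has a subgroup $D=P.H$, where $P=O_p(D)$, the quotient $H$ is non-abelian simple, and $C_D(P)\subseteq P$. Then $D^\infty$ maps onto $H$, so it does not centralize $P$. By Lemma 4.2(b) and Proposition 4.4 with $T=H$, in characteristic $p$ we have
$$e(H;\emptyset)\ge1,\qquad e(G;\emptyset)\ge e(H;\emptyset)+1.\tag{9}$$

The table lists subgroups of this form, taken from the ATLAS [At] and written in its notation. We use $p=2$, except for $\mathrm{Ly}$, where $p=5$.

| Bound | Group and subgroup $D$ |
|---|---|
| 2 | $A_8\supset2^3.L_3(2)$; $\ U_4(2)\supset2^4.A_5$; $\ \mathrm M_{22}\supset2^4.A_6$; $\ \mathrm M_{23},\mathrm{McL}\supset2^4.A_7$; $\ \mathrm J_2,\mathrm J_3\supset2^{1+4}.A_5$; $\ \mathrm{HS},\mathrm{O'N}\supset4^3.L_3(2)$; $\ \mathrm{He}\supset2^{1+6}.L_3(2)$; $\ \mathrm{Ru}\supset2^{3+8}.L_3(2)$ |
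| 3 | $L_5(2),\mathrm M_{24},\mathrm{Co}_3\supset2^4.A_8$; $\ \mathrm{Co}_2,\mathrm{Fi}_{22}\supset2^{10}.\mathrm M_{22}$; $\ \mathrm{Fi}_{23}\supset2^{11}.\mathrm M_{23}$; $\ \mathrm{Suz}\supset2^{1+6}.U_4(2)$; $\ \mathrm{HN}\supset2^6.U_4(2)$; $\ \mathrm{Ly}\supset5^3.L_3(5)$ |
| 4 | $\mathrm{Co}_1,\mathrm J_4,\mathrm{Fi}_{24}'\supset2^{11}.\mathrm M_{24}$; $\ \mathrm{Th}\supset2^5.L_5(2)$; $\ \mathrm B\supset2^{1+22}.\mathrm{Co}_2$ |
| 5 | $\mathrm M\supset2^{1+24}.\mathrm{Co}_1$ |

The first row follows from (9). Each later row follows from (9) and the preceding row. The one exception is $\mathrm{Ly}$, where the bound $2$ for $L_3(5)=\mathrm{SL}_3(\mathbb F_5)$ comes from Proposition 6.1. Proposition 4.3 transfers all these bounds to characteristic $0$.

The remaining cases of Theorem D follow from Lemma 4.1, Proposition 6.1, and the inclusions $U_4(2)\subset W(E_6)\subset W(E_7)\subset W(E_8)$. By (6), this proves the bounds on essential dimension.

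Finally, let $X$ be solvably versal in the sense of [GSW], and let $X^\circ$ be its free locus. Over some solvable extension $L$ of $k(V)^G$, the generic torsor maps equivariantly to $X^\circ$. It is therefore pulled back from a point of $X^\circ/G$, whose residue field has transcendence degree at most $\dim X$. So $\dim X\ge\operatorname{ed}(k(V)\mid L)\ge\ell$. $\square$

In the language of [GSW], this is an obstruction to special points: if $\dim X<\ell$, then the generic twist of $X^\circ$ has no point over the solvable closure.

## 8. The sextic over abelian extensions: Theorem E

Proposition 4.4 does not apply to $A_6$, since the normalizers of its nontrivial $p$-subgroups are solvable. For abelian extensions we can use a path of valuations instead of a single one.

Let $G=A_6$, let $V$ be a faithful representation, and put $M=k(V)$ and $K=M^G$. We show that $\operatorname{ed}(M\mid L)\ge2$ for every abelian $L/K$. Theorem E then follows by restricting the permutation representation from $A_n$ to $A_6$, since abelian extensions remain abelian under base change.

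Suppose instead that $M\subseteq L\overline{F_0}$, where $F_0\subseteq L$ has transcendence degree at most $1$. We may assume that $L/K$ is finite and that $F_0$ is algebraically closed in $L$. Put $\widetilde M=ML$.

Restriction identifies $\operatorname{Gal}(LF_0^{\rm sep}/L)$ with $\operatorname{Gal}(F_0^{\rm sep}/F_0)$. So $\widetilde M=LF$ for a finite Galois extension $F/F_0$. Since $G$ is perfect, $M\cap L=K$. We are therefore in the following situation.

> $(*)$ The extension $\widetilde M/K$ is Galois with group $G\times A$, where $A$ is finite abelian and $\widetilde M^A=M$. There is a $G$-stable subfield $F\subseteq\widetilde M$, of transcendence degree at most $1$, on which $G$ acts faithfully.

**Step 1: reduction to characteristic $2$.** Take the Gauss valuation of Proposition 4.3 with $p=2$, and extend it to a valuation $v$ on $\widetilde M$. Its decomposition group surjects onto $G$, so the commutator subgroup of the decomposition group is $G\times1$. Its inertia group lies in $1\times A$, because $G$ acts faithfully on $Mv=k_2(V_2)$.

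Thus the separable closure of $Kv=k_2(V_2)^G$ in $\widetilde Mv$ is Galois with group $G\times A'$, where $A'$ is abelian and has fixed field $Mv$.

The kernel of $G$ on $Fv$ is an inertia group. It is solvable and normal, hence trivial. Replacing $Fv$ by its image under a power of Frobenius, we obtain $(*)$ over $k_2$.

So assume $\operatorname{char}k=2$. The field $F$ is finitely generated and differs from $k$. Hence $F=k(X)$ for a smooth projective curve $X$ with faithful $G$-action.

**Step 2: a path of valuations.** Let $B_0\subset G$ be the stabilizer of $\{5,6\}$, and let $B_1\subset G$ be the stabilizer of the partition $12|34|56$. Both are isomorphic to $S_4$. Their normal four-groups are
$$P_0=\langle(12)(34),(13)(24)\rangle,\qquad P_1=\langle(12)(34),(12)(56)\rangle.$$
Both $P_i$ lie in $B_0\cap B_1$, and $[P_0,P_1]\ne1$.

The group $[B_0,B_0]$ is the alternating group on $\{1,2,3,4\}$, and $[B_1,B_1]$ contains $(135)(246)$. These two commutator subgroups therefore generate $G$.

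Any two filtrations of a finite-dimensional vector space have a common adapted basis. Choose such a basis $x_j$ for the $P_0$- and $P_1$-filtrations of $V$, with weights $w_{0j}$ and $w_{1j}$. For $\tau\in[0,1]$, let $v_\tau$ be the monomial valuation on $M$, trivial on $k$, with
$$v_\tau(x_j)=(1-\tau)w_{0j}+\tau w_{1j}.$$
For $b\in M^\times$, the function $\tau\mapsto v_\tau(b)$ is continuous.

Let $D_\tau$ and $I_\tau$ be the decomposition and inertia groups of $v_\tau$ in $G$. Since $B_i$ preserves the $P_i$-filtration,
$$B_0\subseteq D_0,\qquad B_1\subseteq D_1,\qquad P_0,P_1\subseteq D_\tau\ \text{ for all }\tau.$$

If $g\in P_0$, then $g-1$ raises the first filtration and preserves the second. So for $\tau<1$ we have $v_\tau(gx_j-x_j)>v_\tau(x_j)$ for all $j$. The inequality $v_\tau(gb-b)>v_\tau(b)$ follows for monomials $b$, then for nonzero polynomials, and then for all $b\in M^\times$.

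Hence $P_0\subseteq I_\tau$ for $\tau<1$. Likewise $P_1\subseteq I_\tau$ for $\tau>0$. In every case,
$$[D_\tau,I_\tau]\supseteq[P_0,P_1]\ne1.$$

Let $u$ be any extension of $v_\tau$ to $\widetilde M$. Its decomposition and inertia groups in $G\times A$ surject onto $D_\tau$ and $I_\tau$. Since $A$ is abelian, taking commutators shows that they contain $[D_\tau,D_\tau]\times1$ and $[D_\tau,I_\tau]\times1$, respectively.

So a nontrivial element of $G$ fixes $u$ and acts trivially on $Fu$. As $G$ is faithful on $F$, the valuation $u$ is nontrivial on $F$. Its center $c(u)$ is therefore a closed point of $X$, and this point is fixed by $[D_\tau,D_\tau]$.

**Step 3: the centers do not move.** The extensions of $v_\tau$ to $\widetilde M$ are the valuations $u\circ a$ with $a\in A$. For a closed point $z\in X$, put
$$\nu_z(\tau)=\#\{a\in A:\ c(u\circ a)=z\}.$$
This does not depend on the choice of $u$, and $\sum_z\nu_z(\tau)=|A|$.

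By Riemann–Roch, choose $h\in F$ with a pole at $z$ and no other pole. Then $\nu_z(\tau)$ is the number of $a\in A$ with $u(ah)<0$. Write
$$\prod_{a\in A}(Y-ah)=\sum_i b_iY^{|A|-i},\qquad b_i\in M.$$
By the theory of Newton polygons, $\nu_z(\tau)$ is the smallest index $i$ at which $v_\tau(b_i)$ is minimal. By continuity, $\nu_z(\tau)\ge\nu_z(\tau_0)$ for all $\tau$ near a given $\tau_0$.

Apply this to the finitely many $z$ with $\nu_z(\tau_0)>0$. Since $\sum_z\nu_z$ is constant, all the $\nu_z$ are constant near $\tau_0$. Hence they are constant on $[0,1]$.

Choose $z$ with $\nu_z>0$. It is the center of an extension of $v_0$ and of an extension of $v_1$. So it is fixed by $[B_0,B_0]$ and by $[B_1,B_1]$, and hence by $A_6$. But the stabilizer of a point for a faithful action on a smooth curve is an inertia group, and so is solvable. This contradiction proves Theorem E. $\square$
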